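# The finite Kuramoto model at all times: Kopell's problem below threshold and sharp bounds on the order parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ Kuramoto oscillators with independent frequencies drawn from a bounded density. Below the critical coupling, we prove that the long-time root mean square of the order parameter is $O(N^{-1/2})$, simultaneously for all initial phases. This rate is optimal and settles Kopell's problem in the whole subcritical range. We also prove the predicted upper bounds $O(N^{-1/5})$ at threshold and $r_K+O(N^{-1/2})$ above it, where $r_K$ is Kuramoto's value. For the kinetic equation we prove that incoherence attracts all measure-valued data up to the sharp threshold.

## 1. Introduction

The Kuramoto model with coupling $K>0$, and its order parameter, are
$$\dot\theta_j=\omega_j+\frac KN\sum_{k=1}^N\sin(\theta_k-\theta_j),\qquad r(t)=\Big|\frac1N\sum_{j=1}^Ne^{i\theta_j(t)}\Big|.\tag{1}$$
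The frequencies $\omega_j$ are independent with a bounded density $g$. Put
$$B=\|g\|_\infty,\qquad K_c=\frac2{\pi B},\qquad h(\omega)=\frac{\omega^2}{1+\omega^2}.$$
At and above $K_c$ we use the following hypotheses. Centred Gaussians and Lorentzians satisfy all three.

* **(H1)** $g$ is even and nonincreasing on $[0,\infty)$.
* **(H2)** $g\le B-\kappa h$ for some $\kappa>0$. This follows from (H1) and $g''(0)<0$.
* **(H3)** $\int|\omega|^\alpha g\,d\omega<\infty$ for some $\alpha>0$.

Under (H1), Kuramoto [1] predicted that $r\approx0$ for $K<K_c$ and $r\approx r_K$ for $K>K_c$. Here $r_K\in(0,1)$ solves
$$\Psi(r_K)=1,\qquad \Psi(r)=K\int_{-1}^1g(Krx)\sqrt{1-x^2}\,dx .$$

Strogatz's survey [2] singles out two unsolved problems. The first is due to Kopell: show that, for large finite $N$, most frequencies and most initial phases, $r(t)$ stays within $O(N^{-1/2})$ of Kuramoto's value for a large fraction of the time. The second concerns the local and global stability of Kuramoto's states when $N=\infty$.

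To treat both at once, let $f_0$ be a probability measure on $\mathbb T\times\mathbb R$ with frequency marginal $\mu$. Define $\Theta_t(\theta,\omega)$ by
$$\dot\Theta_t=\omega+K\operatorname{Im}\big(\eta(t)e^{-i\Theta_t}\big),\qquad\Theta_0=\theta,\qquad\eta(t)=\int e^{i\Theta_t}df_0,\qquad r=|\eta|.\tag{2}$$
This problem is globally well posed [3, 4]. The image $f_t$ of $f_0$ under $(\theta,\omega)\mapsto(\Theta_t,\omega)$ solves the kinetic Kuramoto equation. Empirical measures give (1).

### Previous results

*Finite $N$.* The mean-field limit [3] controls (1) for times of order $\log N$. Results for all times are known at strong coupling, for example those of Ha and Ryoo [5], and in the KAM regime of very weak coupling at fixed $N$. The review of Dietert and Fernandez [6] records that there are no rigorous results when interaction and heterogeneity balance, and I know of no later one.

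The scalings $N^{-1/2}$ away from $K_c$ and $N^{-1/5}$ at $K_c$ have been obtained by formal arguments and simulation [7–10].

*The kinetic equation.* Local stability of incoherence was proved by Chiba [11], by Fernandez, Gérard-Varet and Giacomin [12], and by Dietert [4]. Local stability of partially locked states was proved in [13].

The best global result is Dietert's [4, Theorem 1]. For data of finite energy, such as $L^2$ densities, $\int_0^\infty r^2dt<\infty$ provided
$$K<K_{ec}:=2\Big/\int_0^\infty|\hat g(\xi)|\,d\xi .$$
Always $K_{ec}\le K_c$. Under (H1), equality holds exactly when $\hat g\ge0$, as for Gaussians and Lorentzians. (The equality stated in [6] needs this sign condition.) The inequality is strict for $g\propto(1+\omega^4)^{-1}$, and $K_{ec}=0$ for the uniform density.

### New results

For (1), let
$$R_N(T)=\max_{\theta(0)\in\mathbb T^N}\Big(\frac1T\int_0^Tr(t)^2dt\Big)^{1/2}.$$
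Throughout, $C$ and $c$ are positive constants depending only on $g$ and $K$.

**Theorem 1 (finite $N$).** In each case below there are random variables $Z_N\ge0$, depending only on $\omega_1,\dots,\omega_N$, such that the bounds hold for all $N\ge1$ and all $T>0$.

**(a)** If $K<K_c$, then $R_N(T)^2\le C/T+Z_N$ and $\mathbb EZ_N\le C/N$.

**(b)** If $K=K_c$ and (H2), (H3) hold, then $R_N(T)^4\le C/T+Z_N$ and $\mathbb EZ_N\le CN^{-4/5}$.

**(c)** If $K>K_c$ and (H1), (H3) hold, then $R_N(T)\le r_K+C/T+Z_N$ and $\mathbb EZ_N^2\le C/N$.

The rate in (a) is optimal: for any frequencies and Lebesgue-almost all initial phases,
$$\liminf_{T\to\infty}\frac1T\int_0^Tr^2dt\ge\frac1N.\tag{3}$$

**Corollary 2 (Kopell's problem below threshold).** Let $K<K_c$ and $\varepsilon>0$. There is $\Lambda$ such that for every $N$, with probability at least $1-\varepsilon$, *every* trajectory of (1) has the following properties.

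1. On every time interval of length at least $N$, $r(t)\le\Lambda N^{-1/2}$ for a fraction at least $1-\varepsilon$ of the time.
2. Any set of oscillators whose pairwise phase differences, lifted to $\mathbb R$, are $o(t)$ has at most $\Lambda\sqrt N$ members.

**Theorem 3 (kinetic equation).** Let $f_0$ be any probability measure with frequency marginal $g\,d\omega$.

**(a)** If $K<K_c$, then $\displaystyle\int_0^\infty r^2dt\le\frac{\log4}{K(1-K/K_c)}$.

**(b)** If $K=K_c$ and (H2) holds, then $\int_0^\infty r^4dt\le C$.

**(c)** If $K>K_c$ and (H1) holds, then $\big(\frac1T\int_0^Tr^2dt\big)^{1/2}\le r_K+C/T$ for all $T>0$.

In cases (a) and (b), $r(t)\to0$ and $f_t\to\frac1{2\pi}g\,d\theta\,d\omega$ weakly.

Theorems 1 and 3(c) are new even for Gaussian frequencies. Under (H1), neither $K_c$ nor $r_K$ can be improved in either theorem. Indeed, for $K>K_c$ the partially locked state is a stationary solution with $r\equiv r_K$ [2, 6]. Sampling it and using the mean-field limit gives $\liminf_NR_N(T)\ge r_K$ almost surely, for each $T$.

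I do not prove matching lower bounds in Theorem 1(b),(c) when $T\to\infty$ at fixed $N$. Above threshold, therefore, only the upper half of Kopell's statement is settled.

### Method

A related linear problem appears in the work of Sukhtayev and Zumbrun [14] on the BGK operator $L_\xi=-1-i\xi v+\langle\cdot,1\rangle1$. They continue its perturbation determinant in the complex spectral parameter and derive a Parseval identity for the associated generalized Fourier transform. Their eigenvalue disappears at $|\xi|=\sqrt\pi$.

For $g=e^{-\omega^2}/\sqrt\pi$, the linearization of (2) at incoherence acts on the first Fourier mode as $\frac K2(L_{-2/K}+1)$, so their threshold is exactly $K_c$. Chiba [11] studied this linearization by related methods.

We use a determinant and a Parseval identity for the *nonlinear* equation. The frequency becomes the spectral parameter of a Dirac system whose potential is the order parameter itself. The logarithm of the modulus of its determinant bounds the contraction rate of every oscillator. Parseval's identity fixes the integral of this logarithm.

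Several ingredients are classical, and we reprove them in the form needed:

* the Möbius structure of (2) [15] and the use of complex frequencies [16];
* nonlinear Parseval identities and sum rules [17, 18];
* the harmonic conjugacy of Lyapunov exponent and rotation number [19].

Lemma 6 is a mass-concentration comparison in the spirit of [20]. The bound (3) is a time-averaged form of the divergence argument in [5].

## 2. The determinant and its Parseval identity

Let $P_y(x)=\frac{y}{\pi(x^2+y^2)}$. Fix a solution of (2), with arbitrary $\mu$, and a time $T>0$. Write $R^2=\frac1T\int_0^Tr^2dt$.

**Proposition 4.** There is a function $\gamma:\mathbb R\to[0,K]$ whose harmonic extension $U(x,y)=(P_y*\gamma)(x)$ is smooth on $\{y\ge0\}$, and which satisfies
$$KR^2\le\frac{\log4}T+\int\gamma\,d\mu,\tag{4}$$
$$M:=\int\gamma\,d\omega=\frac\pi2K^2R^2,\tag{5}$$
$$W:=-\partial_yU\le1\quad\text{on }\{y\ge0\},\tag{6}$$
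$$V:=\int h\gamma\,d\omega\ge\frac cT\int_0^Tr^4dt.\tag{7}$$
In particular $M^2\le CV$, by Jensen's inequality.

*Proof.* Put $q=K\eta/2$, a continuous function with $|q|\le K/2$. We keep $q$ fixed and vary the frequency. For $\zeta=x+iy\in\mathbb C$ consider
$$\dot u=i\zeta u+qv,\qquad\dot v=\bar qu.\tag{8}$$
Where $v\ne0$, the ratio $z=u/v$ satisfies
$$\dot z=i\zeta z+q-\bar qz^2,\qquad\dot v/v=\bar qz.\tag{9}$$
For $\zeta=\omega$ real, the first equation is the one solved by $e^{i\Theta_t}$. Also
$$\tfrac d{dt}\big(|v|^2-|u|^2\big)=2y|u|^2.\tag{10}$$

Let $(u,v)=(b,a)$ be the solution with initial value $(0,1)$. The function $a(T,\cdot)$ is the Jost function, or perturbation determinant, of (8). It is entire, and it is bounded on $\{y\ge-1\}$ by Gronwall's inequality.

By (10), $|a|^2\ge1+|b|^2$ for $y\ge0$, with equality for $y=0$. So $m=b/a$ satisfies $|m|<1$ for $y\ge0$, and we may define
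$$\log a(T,\zeta)=\int_0^T\bar qm\,dt.$$
By Cauchy's estimates and $|a|\ge1$, this function and each of its $\zeta$-derivatives are bounded on $\{y\ge0\}$. Set
$$U(x,y)=\frac2T\log|a(T,x+iy)|,\qquad\gamma=U(\cdot,0).$$
Then $U$ is harmonic and $0\le U\le K$, so $U=P_y*\gamma$.

*Proof of (4).* For real $\omega$, the pair $e^{i\omega t}(\bar a,\bar b)$ solves (8) with initial value $(1,0)$. Hence the solution with initial value $(e^{i\theta},1)$ has $v=a+e^{i(\theta+\omega t)}\bar b$, which never vanishes. By (9),
$$\int_0^T\bar q\,e^{i\Theta_t}dt=\log a+\log\big(1+e^{i(\theta+\omega T)}\bar b/a\big).\tag{11}$$
The last logarithm is the principal one, since $|b/a|<1$ at all times. Its real part is at most $\log2$. Take twice the real part of (11), integrate against $f_0$, and use $2\operatorname{Re}(\bar q\eta)=Kr^2$. This gives (4).

*Proof of (5).* Duhamel's formula gives
$$m(t,iy)=\int_0^te^{-y(t-s)}(q-\bar qm^2)\,ds.$$
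Thus $|m|\le K/y$, and $y\,m(t,iy)\to q(t)$ boundedly for $t>0$ as $y\to\infty$. By monotone and dominated convergence,
$$\int\gamma\,d\omega=\lim_{y\to\infty}\pi y\,U(0,y)=\frac{2\pi}T\int_0^T|q|^2dt=\frac\pi2K^2R^2 .$$

*Proof of (6).* We have $\dot\Theta_t=\omega-2\operatorname{Im}(\bar qe^{i\Theta_t})$. The last term of (11) has mean zero in $\theta$, so
$$\frac1{2\pi}\int_0^{2\pi}(\Theta_T-\theta)\,d\theta=\omega T-2\operatorname{Im}\log a(T,\omega).$$
The derivative $\psi=\partial_\omega\Theta_t$ solves $\dot\psi=1-2\operatorname{Re}(\bar qe^{i\Theta_t})\psi$ with $\psi(0)=0$, so it is nonnegative. Hence $\frac2T\partial_\omega\operatorname{Im}\log a\le1$.

By the Cauchy–Riemann equations, this says $W\le1$ on $\{y=0\}$. Since $W$ is bounded and harmonic, (6) follows.

*Proof of (7).* Let $m=m(t,i)$. By (9),
$$\operatorname{Re}(\bar qm)=\frac{|m|^2}{1-|m|^2}-\frac12\frac d{dt}\log(1-|m|^2).$$
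Since $m(0)=0$, it follows that $\operatorname{Re}\int_0^T\bar qm\,dt\ge\int_0^T(|m|^2+|m|^4)\,dt$. Now $V=M-\pi U(0,1)$, so
$$\frac{TV}{2\pi}=\int_0^T\big(|q|^2-\operatorname{Re}\bar qm\big)dt=\int_0^T\big(|q-m|^2-|m|^2+\operatorname{Re}\bar qm\big)dt\ge\int_0^T\big(|q-m|^2+|m|^4\big)dt.$$
Finally $|q|^4\le8|q-m|^4+8|m|^4$ and $|q-m|\le1+K/2$. ∎

## 3. Consequences for the harmonic extension

From (6), $P_y\le1/(\pi y)$ and $|\partial_yP_y|\le P_y/y$ we obtain
$$\gamma\le U(\cdot,y)+y,\qquad|W|\le\frac Uy,\qquad U\le\min\Big(\frac M{\pi y},\,2\sqrt M\Big).\tag{12}$$
The bound $2\sqrt M$ comes from taking $y=\sqrt M$ in the first inequality.

**Lemma 5.** For $y,L>0$,
$$\int|W(x,y)|\,dx\le\frac My,\qquad\int\frac{|W(x,y)|}{1+x^2/L^2}\,dx\le2\pi L+\frac ML.\tag{13}$$
For every bounded Lipschitz function $\chi\ge0$ on $\{y\ge0\}$,
$$E:=\iint\chi^2|\nabla U|^2\le2\int\chi(x,0)^2\gamma\,dx+4\iint U^2|\nabla\chi|^2.\tag{14}$$

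*Proof.* The first bound follows from (12). For the second, (6) gives $|W|\le2-W$, and the weight equals $\pi LP_L$. So the integral is at most $\pi L\,(2-W(0,y+L))$, and (12) applies.

For compactly supported $\chi$, Green's formula and (6) give
$$E=\int\chi(x,0)^2\gamma\,W(x,0)\,dx-2\iint\chi U\,\nabla\chi\cdot\nabla U\le\int\chi(x,0)^2\gamma\,dx+\frac E2+2\iint U^2|\nabla\chi|^2 .$$
In general, multiply $\chi$ by a cutoff $\phi_n$ equal to $1$ on $\{|\zeta|\le n\}$, supported in $\{|\zeta|\le2n\}$, with $|\nabla\phi_n|\le1/n$. The error vanishes in the limit, because $\iint U^2|\nabla\phi_n|^2\le2KM/n$. ∎

**Lemma 6.** Under (H1), $\int g\,U(\cdot,y)\le KR^2\Psi(R)$ for all $y\ge0$.

*Proof.* We may assume $R>0$ and, by continuity, $y>0$. Let $A=KR$ and $s_A(x)=\sqrt{(A^2-x^2)_+}$. Then $\int s_A=M$ and $\int gs_A=KR^2\Psi(R)$.

Let $p$ be the even part of $U(\cdot,y)$, and let $\mathcal H$ be the Hilbert transform, with kernel $1/(\pi x)$. The function $\mathcal Hp$ is odd, and its derivative is the even part of $W(\cdot,y)$. So (6) gives $\mathcal Hp(x)\le x$ for $x\ge0$. Since $\mathcal Hs_A(x)=x$ on $(-A,A)$,
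$$\mathcal H(p-s_A)\le0\quad\text{on }(0,A).$$

The function $D(x)=\int_0^x(p-s_A)$ is odd and bounded. It is nonpositive for $x\ge A$, because $p\ge0$ and $\int p=\int s_A$.

Suppose $D$ is positive somewhere on $[0,\infty)$. Then its maximum there is attained at some $x_0\in(0,A)$. Integrating by parts and using oddness,
$$\pi\mathcal H(p-s_A)(x_0)=\int_0^\infty\Big[\frac{D(x_0)-D(x)}{(x_0-x)^2}+\frac{D(x_0)+D(x)}{(x_0+x)^2}\Big]dx\ge\int_0^\infty\frac{2D(x_0)}{(x_0+x)^2}\,dx>0.$$
This is a contradiction, so $D\le0$ on $[0,\infty)$.

By (H1), $g=\int\mathbf 1_{[-\ell,\ell]}\,d\sigma(\ell)$ almost everywhere, for a positive measure $\sigma$ on $(0,\infty)$ of mass $B$. Therefore $\int g\,(p-s_A)=2\int D\,d\sigma\le0$. ∎

The same representation gives
$$\Psi(r)=2K\int\!\!\int_0^{\min(1,\,\ell/(Kr))}\sqrt{1-x^2}\,dx\,d\sigma(\ell).$$
Thus $\Psi$ is $C^1$ and nonincreasing on $(0,\infty)$, with $\Psi(0+)=K/K_c$. Moreover $\Psi'(r)<0$ whenever $\Psi(r)<K/K_c$, and $\Psi(1)<\int g=1$.

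For $K>K_c$, the root $r_K$ is therefore unique and $\Psi'\le-c$ on $[r_K,1]$. Hence
$$R-r_K\le C\,R^2\big(1-\Psi(R)\big)\qquad\text{for }r_K\le R\le1.\tag{15}$$

## 4. Proof of Theorem 3

With $\mu=g\,d\omega$, (4) and (5) give
$$\int\Big(\frac2{\pi K}-g\Big)\gamma\,d\omega\le\frac{\log4}T.\tag{16}$$
If $K<K_c$, the left side is at least $KR^2(1-K/K_c)$, which proves (a). In case (b) it is at least $\kappa V$, and (7) gives the claim. Part (c) follows from (4), Lemma 6 and (15).

It remains to prove convergence in cases (a) and (b). The function $\eta$ is uniformly continuous, since
$$|\eta(t)-\eta(s)|\le\int\min\big(2,(|\omega|+K)|t-s|\big)\,g\,d\omega .$$
As $r\in L^4(0,\infty)$, we get $r(t)\to0$.

For weak convergence it suffices to show that
$$\int\varphi(\omega)e^{ik\Theta_t}df_0\to0\qquad\text{for integers }k\ge1\text{ and Borel }\varphi\text{ with }|\varphi|\le1.\tag{17}$$
By (16), $\int(\frac2{\pi K}-g)\log|a(t,\omega)|\,d\omega\le\log2$ for all $t$. The weight is positive almost everywhere. So for each $\varepsilon>0$ there is $\Lambda$ with $\mu\{|a(t,\cdot)|>\Lambda\}\le\varepsilon$ for all $t$.

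By (9) and $|a|^2-|b|^2=1$,
$$\partial_\theta\Theta_t=|v|^{-2}\le(|a|-|b|)^{-2}\le4|a|^2 .$$
Rounding the initial phase to the grid $\frac{2\pi}n\mathbb Z$ therefore changes the integral in (17) by at most $2\varepsilon+8\pi k\Lambda^2/n$, uniformly in $t$.

After rounding, the integral is a finite sum of terms $\int\varphi_1(\omega)z_t(\omega)^kd\omega$. Here $\varphi_1\in L^1(\mathbb R)$, and $z_t$ solves (9) with a unimodular initial value independent of $\omega$. By (10), $z_t$ extends holomorphically to $\{y\ge0\}$ with $|z_t|\le1$. For $y>0$,
$$|z_t(x+iy)|\le e^{-yt}+K\int_0^te^{-y(t-s)}r(s)\,ds\to0 .$$
Thus $\int P_y(x-\omega)z_t(\omega)^kd\omega=z_t(x+iy)^k\to0$. The Poisson kernels span a dense subspace of $L^1$, so (17) follows. ∎

## 5. Proof of Theorem 1

Now $\mu=\mu_N=\frac1N\sum_j\delta_{\omega_j}$. The function $\gamma$ depends on the frequencies, the initial phases and $T$. We must therefore estimate $\int\gamma\,d\mu_N$ uniformly over all functions allowed by Proposition 4.

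### 5.1 A decomposition over scales

Put $g_y=P_y*g$ and
$$\nu(x,y)=\frac1N\sum_{j=1}^N\big(P_y(x-\omega_j)-g_y(x)\big).$$
The summands are independent and centred. They are bounded by $1/(\pi y)$ and have variance at most $g_y(x)/(\pi y)$. Since $g_y\le B$, for $y\ge1/N$ we have
$$\mathbb E\nu^2\le\frac{g_y}{\pi Ny},\qquad\mathbb E\nu^4\le\frac{3g_y^2}{(\pi Ny)^2}+\frac{g_y}{(\pi Ny)^3}\le\frac{Cg_y}{(Ny)^2}.$$
Hence, for every $\tau\ge0$,
$$\mathbb E\big[\nu^2\mathbf 1_{|\nu|>\tau}\big]\le\frac{Cg_y}{Ny}\min\Big(1,\frac1{Ny\tau^2}\Big).\tag{18}$$

By the semigroup property of $P_y$,
$$I(y):=\int U(\cdot,2y)\,(d\mu_N-g\,d\omega)=\int U(x,y)\nu(x,y)\,dx,$$
$$I'(y)=-2\int W(x,y)\nu(x,y)\,dx .$$
Also $I(\infty)=0$, by (12).

Choose $1/N\le y_0\le y_1\le\infty$, and let $S=\mathbb R\times(y_0,y_1)$. Choose deterministic functions $\tau(x,y)\ge0$ and $\chi(x,y)>0$, with $\chi$ bounded and Lipschitz. Define
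$$X^2=\iint_S\chi^{-2}\nu^2\,\mathbf 1_{|\nu|>\tau}.$$
This random variable depends only on the frequencies.

Insert $\gamma\le U(\cdot,2y_0)+2y_0$ in (4), and write $I(y_0)=I(y_1)+2\iint_SW\nu$. Split $S$ into the sets $\{|\nu|\le\tau\}$ and $\{|\nu|>\tau\}$, and apply Cauchy–Schwarz on the second. With $E$ as in (14), we obtain
$$KR^2\le\frac{\log4}T+2y_0+\int g\,U(\cdot,2y_0)+I(y_1)+2\iint_S|W|\tau+2X\sqrt E .\tag{19}$$
This holds for all initial phases and all $T$.

### 5.2 The subcritical case

Let $\delta=\frac2{\pi K}-B>0$. Fix $\lambda\ge1$ with $8\lambda^{-1/4}\le\delta/2$, and take
$$y_0=\lambda/N,\qquad y_1=\infty,\qquad\tau=(Ny)^{-1/4},\qquad\chi=1.$$
By (18) and $\int g_y=1$,
$$\mathbb EX^2\le C\int_{1/N}^\infty(Ny)^{-3/2}dy\le\frac CN .$$
Lemma 5 gives $\iint_S|W|\tau\le4\lambda^{-1/4}M$ and $E\le2M$. Also $KR^2=\frac2{\pi K}M$ and $\int gU(\cdot,2y_0)\le BM$. So (19) becomes
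$$\frac\delta2M\le\frac{\log4}T+\frac{2\lambda}N+2X\sqrt{2M}.$$
Thus $M\le C(T^{-1}+N^{-1}+X^2)$. By (5), this proves (a) with $Z_N=C(N^{-1}+X^2)$.

### 5.3 Preparation for (b) and (c)

We may assume $\alpha\le1/4$ in (H3). Then
$$\sup_{0<y\le1}\int(1+|x|)^\alpha g_y\,dx<\infty.\tag{20}$$
Take $y_0=1/N$ and $y_1=1$. For $L\in(0,1]$, set
$$\tau=\frac{(Ny)^{-1/2}(L/y)^{1/4}}{1+x^2/L^2}\quad\text{for }y\le L,\qquad\tau=0\quad\text{for }y>L.$$
By (13) and Cauchy–Schwarz,
$$\iint_S|W|\tau\le4\sqrt{L/N}\,\Big(2\pi L+\frac ML\Big),\qquad|I(1)|\le MY,\tag{21}$$
where $Y=\|\nu(\cdot,1)\|_{L^2}$ satisfies $\mathbb EY^2\le1/N$.

Using $\min(1,t)\le t^{\alpha/4}$ in (18), we find on all of $S$ that
$$\mathbb E\big[\nu^2\mathbf 1_{|\nu|>\tau}\big]\le\frac{Cg_y}{Ny}\Big(\frac yL\Big)^{\alpha/8}\Big(1+\frac{|x|}L\Big)^\alpha.\tag{22}$$

### 5.4 The supercritical case

Take $L=1$ and $\chi=1$. By (20) and (22), $\mathbb EX^2\le C/N$. Also $E\le2M\le\pi K^2$. So (19), (21) and Lemma 6 give
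$$KR^2\big(1-\Psi(R)\big)\le\frac{\log4}T+C\big(N^{-1/2}+X+Y\big).$$
By (15), this proves (c) with $Z_N=C(N^{-1/2}+X+Y)$.

### 5.5 The critical case

Take
$$L=N^{-1/5},\qquad\varrho=L+|x|+y,\qquad\chi^2=L^{1/2}\min(1,\varrho)^{3/2}.$$

*The random term.* Since $\chi^{-2}\le L^{-1/2}(1+\varrho^{-3/2})$, (22) gives
$$\mathbb EX^2\le\frac C{NL^{1/2}}\int_0^1\!\!\int g_y\,(1+\varrho^{-3/2})\Big(\frac yL\Big)^{\alpha/8}\Big(1+\frac{|x|}L\Big)^\alpha dx\,\frac{dy}y .$$
By (20), the summand $1$ contributes at most $CL^{-9\alpha/8}\le CL^{-1/2}$ to the double integral. For the summand $\varrho^{-3/2}$, use $g_y\le B$ and substitute $x=L\xi$, $y=Ls$. Its contribution is at most
$$BL^{-1/2}\int_0^\infty\!\!\int s^{\alpha/8-1}(1+|\xi|+s)^{\alpha-3/2}\,d\xi\,ds\le CL^{-1/2},$$
because $9\alpha/8<1/2$. Therefore $\mathbb EX^2\le C/(NL)=CL^4$.

*The energy.* We have
$$\chi(x,0)^2\le\min(1,L+|x|)^2\le2L^2+4h(x),\qquad|\nabla\chi|^2\le2(L/y)^{1/2}.$$
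By (12),
$$\iint U^2|\nabla\chi|^2\le2\int_0^\infty\Big(\frac Ly\Big)^{1/2}M\min\Big(\frac My,2\sqrt M\Big)dy\le CL^{1/2}M^{7/4}\le C(L^4+M^2).$$
Since $M^2\le CV$, (14) yields $E\le C(L^4+V)$.

*Conclusion.* The function $h$ increases with $|\omega|$. At least half the mass of $P_y(x-\cdot)$ lies in $\{|\omega|\ge|x|\}$, so $P_y*h\ge h/2$. By (H2),
$$\int g\,U(\cdot,2y_0)=\int g_{2y_0}\gamma\le BM-\frac\kappa2V .$$
At $K=K_c$ we have $KR^2=BM$. Since $1/N=L^5$, (19) and (21) give
$$V\le C\Big(T^{-1}+L^4+L^2M+MY+X\sqrt{L^4+V}\Big).$$
Using $M\le C\sqrt V$ and Young's inequality, we conclude that
$$R^4\le CV\le C\big(T^{-1}+L^4+X^2+Y^2\big).$$
This proves (b) with $Z_N=C(L^4+X^2+Y^2)$.

### 5.6 The lower bound (3)

The divergence of the vector field (1) is $K(1-Nr^2)$. So the time-$T$ flow of $\mathbb T^N$ has Jacobian $\exp\big(KT(1-NR^2)\big)$, and this Jacobian has mean $1$.

By Markov's inequality, the initial phases with $NR^2\le1-\varepsilon$ have normalized measure at most $e^{-K\varepsilon T}$. The Borel–Cantelli lemma gives (3) along integer $T$. Since $r\le1$, it holds along real $T$ as well. ∎

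## 6. Proof of Corollary 2

By Theorem 1(a) and Markov's inequality, $Z_N\le2C/(\varepsilon N)$ with probability at least $1-\varepsilon/2$. The system is autonomous, so the bound on $R_N(T)$ applies to every time interval of length $T$. For $T\ge N$, Chebyshev's inequality in time gives the first assertion.

Next, (1) implies
$$|\theta_j(T)-\theta_j(0)-\omega_jT|\le KT\,R_N(T).$$
So the frequencies of any set as in the second assertion lie in an interval of length $2K\sqrt{Z_N}$.

Let $F_N$ and $F$ be the distribution functions of $\mu_N$ and $g$. Such an interval contains at most
$$N\big(2KB\sqrt{Z_N}+2\|F_N-F\|_\infty\big)$$
of the frequencies. The Dvoretzky–Kiefer–Wolfowitz inequality [21] states that $\mathbb P(\|F_N-F\|_\infty>s)\le2e^{-2Ns^2}$. Taking $s=\sqrt{\log(4/\varepsilon)/(2N)}$ completes the proof. ∎

## References

1. Y. Kuramoto, *Chemical Oscillations, Waves, and Turbulence*, Springer, 1984.
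2. S. H. Strogatz, From Kuramoto to Crawford: exploring the onset of synchronization in populations of coupled oscillators, *Physica D* 143 (2000), 1–20.
3. C. Lancellotti, On the Vlasov limit for systems of nonlinearly coupled oscillators without noise, *Transport Theory Statist. Phys.* 34 (2005).
4. H. Dietert, Stability and bifurcation for the Kuramoto model, *J. Math. Pures Appl.* 105 (2016); arXiv:1411.3752.
5. S.-Y. Ha, S. Ryoo, Asymptotic phase-locking dynamics and critical coupling strength for the Kuramoto model, *Comm. Math. Phys.* 377 (2020); arXiv:2004.05252.
6. H. Dietert, B. Fernandez, The mathematics of asymptotic stability in the Kuramoto model, *Proc. R. Soc. A* 474 (2018); arXiv:1801.01309.
7. H. Daido, Intrinsic fluctuations and a phase transition in a class of large populations of interacting oscillators, *J. Stat. Phys.* 60 (1990), 753.
8. M. A. Buice, C. C. Chow, Correlations, fluctuations and stability of a finite-size network of coupled oscillators, *Phys. Rev. E* 76 (2007), 031118.
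9. H. Hong, H. Chaté, L.-H. Tang, H. Park, Finite-size scaling, dynamic fluctuations, and hyperscaling relation in the Kuramoto model, *Phys. Rev. E* 92 (2015); arXiv:1503.06393.
10. O. E. Omel'chenko, G. A. Gottwald, Mean-field approach to finite-size fluctuations in the Kuramoto–Sakaguchi model, arXiv:2511.03700.
11. H. Chiba, A proof of the Kuramoto conjecture for a bifurcation structure of the infinite-dimensional Kuramoto model, *Ergodic Theory Dynam. Systems* 35 (2015), 762.
12. B. Fernandez, D. Gérard-Varet, G. Giacomin, Landau damping in the Kuramoto model, *Ann. Henri Poincaré* 17 (2016); arXiv:1410.6006.
13. H. Dietert, B. Fernandez, D. Gérard-Varet, Landau damping to partially locked states in the Kuramoto model, *Comm. Pure Appl. Math.* 71 (2018); arXiv:1606.04470.
14. A. Sukhtayev, K. Zumbrun, Spectral decomposition and decay to grossly determined solutions for a simplified BGK model, arXiv:2012.00734.
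15. S. A. Marvel, R. E. Mirollo, S. H. Strogatz, Identical phase oscillators with global sinusoidal coupling evolve by Möbius group action, *Chaos* 19 (2009), 043104.
16. E. Ott, T. M. Antonsen, Low dimensional behavior of large systems of globally coupled oscillators, *Chaos* 18 (2008), 037113.
17. T. Tao, C. Thiele, *Nonlinear Fourier Analysis*, arXiv:1201.5129.
18. S. A. Denisov, Continuous analogs of polynomials orthogonal on the unit circle and Krein systems, *Int. Math. Res. Surv.* (2006).
19. R. Johnson, J. Moser, The rotation number for almost periodic potentials, *Comm. Math. Phys.* 84 (1982), 403–438.
20. V. Ferone, B. Volzone, Symmetrization for fractional elliptic problems: a direct approach, *Arch. Ration. Mech. Anal.* 239 (2021).
21. P. Massart, The tight constant in the Dvoretzky–Kiefer–Wolfowitz inequality, *Ann. Probab.* 18 (1990), 1269–1283.
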